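\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\divx}{\operatorname{div}_x}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{On the incompressible porous media equation:\\
global in time results for H\"older and critical data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
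We study the incompressible porous media equation in the stable regime, in every dimension $d\ge2$. On $\T^{d-1}\times\R$ we consider densities that decrease uniformly with height and have a gradient bounded in $C^\alpha$. If the level sets have small slope, we show that the solution is global and unique, and that it converges in $C^{1,\gamma}$, $\gamma<\alpha$, to the stratified rearrangement of the data. Consequently every uniformly decreasing $C^{1,\alpha}$ stratification is stable under $C^{1,\alpha}$ perturbations, for any $\alpha>0$ and with no decay at infinity. We also obtain global solutions on $\R^d$ for perturbations of the linear profile that are small in the scale invariant space $\dot B^{1+d/p}_{p,1}$, $p<\infty$.
\end{abstract}

\section{Introduction}

We study an incompressible fluid of variable density that moves through a porous medium under gravity. The dimension is $d=n+1\ge 2$, the horizontal variable is $x$, the height is $y$, and $e_d$ is the upward unit vector. With all physical constants equal to one, the density $\rho$, the velocity $u$ and the pressure $\Pi$ solve
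\begin{equation}\label{IPM}
\rho_t+u\cdot\nabla\rho=0,\qquad u+\nabla\Pi=-\rho e_d,\qquad \nabla\cdot u=0 .
\end{equation}
This is the incompressible porous media (IPM) equation. A density with two values leads to the Muskat problem. Here the density is continuous, and the domain is either the cylinder $\T^n\times\R$, with $\T=\R/2\pi\Z$, or the whole space $\R^d$.

Every stratified density $\rho_*(y)$ is a steady state. In terms of $\theta=\rho-\rho_*$, Darcy's law reads
\begin{equation}\label{darcy}
u=-\PP(\theta e_d),
\end{equation}
where $\PP$ is the Leray projector. On the cylinder, \eqref{darcy} selects the bounded velocity with periodic pressure and no net vertical flux. By a \emph{Lipschitz solution} we mean a solution of the transport equation in \eqref{IPM}, with $u$ given by \eqref{darcy}, such that $\theta\in L^\infty_{loc}([0,\infty);W^{1,\infty}\cap L^p)$. Here $p=\infty$ on the cylinder and $d<p<\infty$ on $\R^d$.

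Linearization at $\rho_*=-y$ gives
\begin{equation}\label{lin}
\widehat\theta_t(\xi)=-\frac{|\xi'|^2}{|\xi|^2}\,\widehat\theta(\xi),\qquad \xi=(\xi',\xi_d).
\end{equation}
So perturbations are damped when the heavier fluid lies below. Unlike the linearized Muskat equation, \eqref{lin} has no smoothing effect, and the damping degenerates at nearly vertical frequencies.

In two dimensions, \eqref{IPM} is locally well posed in $H^k$, $k>2$, and in $C^{1,\alpha}$, $\alpha>0$ \cite{CGO}. Smooth solutions can create small scales \cite{KY}, and finite time blow-up from smooth data has recently been announced \cite{Zh}. That a stable stratification prevents this was first shown by Elgindi \cite{El} for perturbations in $H^{20}$. The channel was treated in \cite{CCL}, and the regularity was lowered to about three derivatives in \cite{BCP,JK,Pa}. Bianchini, Jo, Park and Wang \cite{BJPW} reached $H^k(\T\times\R)$ for all $k>2$, near uniformly decreasing profiles with $\rho_*'\in C^{k+1}$. Bianchini, Crin-Barat, Shou and Wang \cite{BCSW} proved global well-posedness on $\R^2$ at critical Besov regularity, and stability in $H^k(\R^2)$ for $k>2$. See also \cite{BMN,LL} for further sharp results and \cite{WY} for a free boundary version. The exponent $2$ cannot be improved: there is instability below $H^2$ \cite{KY} and ill-posedness in $H^2$ \cite{BCM}. The equation is also ill-posed in $W^{1,\infty}$ \cite{XY}.

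These results leave open the second classical well-posedness class. A $C^{1,\alpha}$ function need not have more than $1+\alpha$ derivatives in $L^2$, even locally, so it may lie in the range where the Sobolev theory gives instability. We know of no stability theorem for such data. Our aim is to prove one, in every dimension. We show that a density on the cylinder with
\begin{equation}\label{hyp}
\partial_y\rho_0\le -\frac1M,\qquad \|\nabla\rho_0\|_{C^\alpha}\le M,\qquad \|\nabla_x\rho_0\|_{L^\infty}\le\ep_0
\end{equation}
gives a unique global solution, which converges to a stratified state in $C^{1,\gamma}$. Here $0<\gamma<\alpha<1$ and $M\ge1$ are arbitrary, and $\ep_0$ depends only on $d,\alpha,\gamma,M$. Only the slope of the level sets has to be small. The data need not decay, and the profile is allowed to be as rough as the perturbation.

The main idea comes from the work of Constantin, C\'ordoba, Gancedo, Rodr\'iguez-Piazza and Strain on the Muskat problem \cite{CCGRS} (see also \cite{CCGS}). They measure an interface $f$ in the Wiener norm $\int|\xi||\hat f|\,d\xi$ and expand the velocity in powers of the slope. Each term is bounded by the linear dissipation times a power of this norm, so the norm decreases when it is small. We regard a monotone density as a continuum of interfaces, with heights $f_*(s)+g(x,s)$, and apply the idea to $g$. For \eqref{lin} the dissipation is the much weaker quantity $\int|\xi'|^2|\xi|^{-1}|\hat g|\,d\xi$. It still controls the square of the slope, because
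\begin{equation}\label{CS}
\Big(\int|\xi'||\hat g|\,d\xi\Big)^2\le\int|\xi||\hat g|\,d\xi\int\frac{|\xi'|^2}{|\xi|}|\hat g|\,d\xi ,
\end{equation}
and this is what the nonlinear terms require. The Wiener norm itself cannot be used, since transport loses a derivative in it and it is infinite for general H\"older functions. We keep the $\ell^1$ sum over frequencies, but replace single frequencies by rectangles on which the symbol in \eqref{lin} is almost constant. On each rectangle the equation is then a transport equation with scalar damping, which obeys a maximum principle.

Level sets were used to describe the limit state in \cite{Pa,BJPW}, following \cite{DGL}. The closest work to ours is \cite{BCSW}, where the planar equation is written in level set (isopycnal) coordinates, so that the transport is horizontal, and is treated with anisotropic commutator estimates. We use both devices. What is new here is the estimate in $L^\infty$ based norms, the treatment of large rough profiles, and the extension to all dimensions. Our norms are anisotropic Besov norms in the spirit of \cite{CZ}, with time suprema taken as in \cite{CL}. Standard facts on Bernstein's inequalities and Besov spaces can be found in \cite{BCD}.

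In Section \ref{sec:norm} we introduce the norm and prove a commutator estimate. In Section \ref{sec:level} we derive the equation for the level sets and estimate the velocity. In Section \ref{sec:global} we solve this equation for all time by means of a viscous regularization. Section \ref{sec:holder} contains the main result, Theorem \ref{thm:holder}, for data satisfying \eqref{hyp}. In Section \ref{sec:critical} we treat data in critical spaces on $\R^d$.

\section{A Wiener-type norm}\label{sec:norm}

Sections \ref{sec:norm}--\ref{sec:global} cover two settings at once:
\begin{itemize}
\item[(C)] the domain is $\T^n\times\R$, $p=\infty$, and $\sigma,\tau>0$ satisfy $\sigma+\tau<\alpha<1$;
\item[(R)] the domain is $\R^d$, $d<p<\infty$, $\sigma=n/p$ and $\tau=1/p$.
\end{itemize}
The vertical variable is now called $s$, and $\|\cdot\|_p$ is the $L^p$ norm. In (C) we view functions as periodic functions on $\R^d$, and $\av F$ is the mean of $F$ in $x$.

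Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put $\psi_k(t)=\chi(2^{-k}t)-\chi(2^{1-k}t)$ and
$$
P_{k,j}=\psi_k(|D_x|)\,\psi_j(|D|),\qquad m_{k,j}=2^{\sigma k+\tau j}.
$$
In (R) the indices run over $\Z$. In (C) they run over $k,j\ge-1$, and $\psi_{-1}(t)$ is replaced by $\chi(2t)$, so that $\psi_{-1}(|D_x|)F=\av F$. The operators $P_{k,j}$ are uniformly bounded on $L^p$ and vanish unless $k\le j+1$. We call $P_{k,j}F$ a \emph{block}. Let $\cI$ be the set of pairs with $k\le j+1$, restricted in (C) to $k,j\geq0$. In (C) the blocks indexed by $\cI$ add up to $F-\av F$. Define
\begin{equation}\label{norm}
\|F\|=\sum_{k,j}m_{k,j}\|P_{k,j}F\|_p .
\end{equation}
Let $X$ be the Banach space of bounded continuous functions with $\|F\|<\infty$, required in (R) to vanish at infinity. Let
$$
Y=\{F\in L^p:\ \|\nabla F\|<\infty\},\qquad \|F\|_Y=\|F\|_p+\|\nabla F\|.
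$$
Both norms are translation invariant. By Fatou's lemma they are lower semicontinuous under bounded, locally uniform convergence.

\begin{lemma}\label{lem:X}
\begin{enumerate}
\item[(i)] $\|F\|_\infty\lesssim\|F\|$ and $\|FG\|\lesssim\|F\|\|G\|$ for $F,G\in X$.
\item[(ii)] The operators $\partial_i\partial_l\Delta^{-1}$ $(i,l\le d)$ and $\partial_i\partial_l\Delta_x^{-1}$ $(i,l\le n)$ are bounded on $X$. In (C) they are defined on $\av F$ as multiplication by $\delta_{id}\delta_{ld}$ and by $0$, respectively.
\item[(iii)] If $F\in Y$, then $F,\nabla F\in X$ and $\|F\|\lesssim\|F\|_Y$. In (C), $\|F-\av F\|\lesssim\|\nabla F\|$. Finite sums of blocks are dense in $X$ and in $Y$.
\item[(iv)] In (R), $\|F\|\lesssim\|F\|_{\dot B^{d/p}_{p,1}}$. In (C), $\|F\|_{C^\tau}\lesssim\|F\|\lesssim\|F\|_{C^{\alpha'}}$ for $\sigma+\tau<\alpha'<1$.
\item[(v)] In (C), if $\phi:\R\to\R$ is bi-Lipschitz, then $\|F(x,\phi(s))\|\approx\|F\|$, with constants that depend on $\phi$ only through its bi-Lipschitz constant.
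\end{enumerate}
\end{lemma}

\begin{proof}
Bernstein's inequality gives $\|P_{k,j}F\|_\infty\lesssim m_{k,j}\|P_{k,j}F\|_p$. So $F\in X$ is the uniformly convergent sum of its blocks, and it suffices to estimate products of blocks. Let $F_1,F_2$ be blocks with indices $(k_1,j_1)$, $(k_2,j_2)$, and write $k_\pm,j_\pm$ for the larger and the smaller indices. We have
$$
\|F_1F_2\|_p\lesssim m_{k_-,j_-}\|F_1\|_p\|F_2\|_p .
$$
In (C) this is trivial. In (R), if one factor carries both smaller indices, put it in $L^\infty$. Otherwise, say $k_2=k_-$ and $j_1=j_-$, use $\|F_1F_2\|_p\le\|F_1\|_{L^p_xL^\infty_s}\|F_2\|_{L^\infty_xL^p_s}$ and Bernstein's inequality in $s$ and in $x$. The spectrum of $F_1F_2$ lies in $\{|\xi'|\le2^{k_++2},\ |\xi|\le2^{j_++2}\}$. Summing two geometric series, we get $\|F_1F_2\|\lesssim m_{k_+,j_+}\|F_1F_2\|_p$. Since $m_{k_+,j_+}m_{k_-,j_-}=m_{k_1,j_1}m_{k_2,j_2}$, (i) follows.

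The operators in (ii) are uniformly bounded on blocks, because their symbols are homogeneous of degree zero and are localized to an annulus in $\xi$ or in $\xi'$.

For (iii), note that $F\in L^p$ is the sum of its blocks in the sense of distributions, and that $\|P_{k,j}F\|_p\lesssim\|F\|_p$. Also $\|P_{k,j}F\|_p\lesssim2^{-j}\|P_{k,j}\nabla F\|_p$, except for $j=-1$ in (C). Use the first bound for $j<0$ and the second for $j\ge0$. Density follows by truncating the sum of the blocks.

For (iv), sum first over $k\le j+1$, and use the Littlewood--Paley description of the Besov and H\"older norms.

For (v), let $F$ be a block with indices $(k,j)$ and $\tilde F=F(x,\phi(s))$. Then $\tilde F$ has the same horizontal spectrum and the same supremum as $F$, and $\|\nabla\tilde F\|_\infty\lesssim2^j\|F\|_\infty$. So $P_{k',j'}\tilde F$ vanishes unless $|k'-k|\le1$, and it is bounded by $C\min(1,2^{j-j'})\|F\|_\infty$. Since $0<\tau<1$, this gives $\|\tilde F\|\lesssim m_{k,j}\|F\|_\infty$. Apply the same to $\phi^{-1}$.
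\end{proof}

We also need a finer decomposition. Fix $\varphi\in C_c^\infty((-1,1)^d)$ with $\sum_{l\in\Z^d}\varphi(\cdot-l)=1$, and a large integer $K$. For $Q=(k,j,l)$ with $(k,j)\in\cI$ and $l\in\Z^d$, let
$$
P_Q=P_{k,j}\,\varphi\big((K2^{-k}D_x,\,K2^{-j}D_s)-l\big),\qquad F_Q=P_QF,\qquad m_Q=m_{k,j}.
$$
We keep only those $Q$ for which the symbol is not identically zero. There are at most $CK^d$ of them for each $(k,j)$, so
\begin{equation}\label{fine}
\|P_{k,j}F\|_p\le\sum_l\|F_{(k,j,l)}\|_p\le C_K\|P_{k,j}F\|_p .
\end{equation}
Choose a point $\xi_Q=(\zeta,\eta)$ in the support of the symbol of $P_Q$. Then $|\zeta|\approx2^k$ and $|\xi_Q|\approx2^j$. Bernstein's inequality for $e^{-i\xi_Q\cdot(x,s)}F_Q$ gives, with $C$ independent of $K$,
\begin{equation}\label{freeze}
\begin{gathered}
\|(\nabla-i\xi_Q)F_Q\|_p\le CK^{-1}2^j\|F_Q\|_p,\\
\|(\Delta_x+|\zeta|^2)F_Q\|_p\le CK^{-1}4^k\|F_Q\|_p .
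\end{gathered}
\end{equation}

For $h\in X$ and $z=(z',z_d)\in\R^d$ put
$$
\omega_{k,j}(h)=\sup_z\frac{\|h(\cdot+z)-h\|}{1+2^k|z'|+2^j|z_d|}.
$$

\begin{lemma}\label{lem:comm}
Let $h\in X$, and let $F$ be a block with indices $(k,j)\in\cI$. Then
\begin{equation}\label{comm}
\sum_Qm_Q\|[P_Q,h]F\|_p\le C_K\,\omega_{k,j}(h)\,m_{k,j}\|F\|_p .
\end{equation}
If $h\in Y$, then $\omega_{k,j}(h)\lesssim2^{-k}\|\nabla_xh\|+2^{-j}\|\partial_sh\|$. In (C), if $h=h(s)\in C^\alpha$, then $\omega_{k,j}(h)\lesssim2^{-\sigma j}\|h\|_{C^\alpha}$.
\end{lemma}

\begin{proof}
Write $\omega=\omega_{k,j}(h)$ and split $h=h_1+h_2$, where
$$
h_1=\chi\big(32\,|(2^{-k}D_x,2^{-j}D_s)|\big)h .
$$
This is a convolution with a Schwartz kernel of integral one at the scale $(2^{-k},2^{-j})$. Hence $\|h_2\|\lesssim\omega$. By \eqref{fine} and Lemma \ref{lem:X}(i), both $\sum m_Q\|P_Q(h_2F)\|_p$ and $\sum m_Q\|h_2P_QF\|_p$ are bounded by the right side of \eqref{comm}.

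The spectra of $F$ and $h_1F$ lie in $\{2^{k-2}\le|\xi'|\le2^{k+2},\ 2^{j-2}\le|\xi|\le2^{j+2}\}$. So $[P_Q,h_1]F$ vanishes unless the first two indices of $Q$ are within $3$ of $k$ and $j$. For such $Q$, the kernel $\kappa_Q$ of $P_Q$ satisfies $\int|\kappa_Q(z)|(1+2^k|z'|+2^j|z_d|)\,dz\le C_K$. Therefore
$$
\|[P_Q,h_1]F\|_p\le\|F\|_p\int|\kappa_Q(z)|\,\|h_1(\cdot-z)-h_1\|_\infty\,dz\le C_K\,\omega\|F\|_p ,
$$
and \eqref{comm} follows.

The first bound for $\omega$ is the mean value inequality in $X$. For the second, use
$$
\|P_{-1,j'}(h(\cdot+z)-h)\|_\infty\lesssim2^{-\alpha j'}(2^{j'}|z_d|)^\sigma\|h\|_{C^\alpha}.
$$
Since $\sigma+\tau<\alpha$, summing over $j'$ gives $\|h(\cdot+z)-h\|\lesssim|z_d|^\sigma\|h\|_{C^\alpha}$. Finally $|z_d|^\sigma\le2^{-\sigma j}(1+2^j|z_d|)$.
\end{proof}

\section{The equation for the level sets}\label{sec:level}

Fix a profile $f_*(s)$ and put $b=f_*'$. In (R) we take $f_*(s)=s$. In (C) we assume
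\begin{equation}\label{profile}
M^{-1}\le b\le M,\qquad\|b\|_{C^\alpha}\le M .
\end{equation}
From now on constants may depend on $d,p$ in (R), and on $d,\alpha,\sigma,\tau,M$ in (C).

If $g\in Y$ and $\|\nabla g\|$ is small, then $\Phi(x,s)=(x,f_*(s)+g(x,s))$ is a bi-Lipschitz $C^1$ diffeomorphism. We define densities $\rho$ and $\rho_*$ by
\begin{equation}\label{rho}
\rho(\Phi(x,s))=-s,\qquad\rho_*(f_*(s))=-s .
\end{equation}
Then $\theta=\rho-\rho_*$ belongs to $L^p\cap W^{1,\infty}$. Let $u$ be given by \eqref{darcy}, and write
$$
U[g]=(V,W)=u\circ\Phi,
$$
with $V$ horizontal and $W$ vertical. The level sets move with the fluid precisely when
\begin{equation}\label{eq:g}
g_t+V\cdot\nabla_xg=W .
\end{equation}

To describe the linear part of $W$ we use the height $r=f_*(s)$ as vertical variable. Put $a(r)=-\rho_*'(r)=1/b(s)$ and
\begin{equation}\label{wdef}
w=\Delta_x\Delta_{x,r}^{-1}(ag).
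\end{equation}
By Lemma \ref{lem:X}(i), (iv) and (v), the norms of a function, of its horizontal gradient and of its vertical derivative change only by bounded factors when we pass between $r$ and $s$. In particular $\|\nabla w\|\lesssim\|\nabla_xg\|$, and $\av w=0$ in (C). In the variable $s$, with $q=\partial_rw$, the equation $\Delta_{x,r}w=a\Delta_xg$ becomes
\begin{equation}\label{wsys}
\partial_sw=bq,\qquad\partial_sq+b\Delta_xw=\Delta_xg .
\end{equation}

\begin{prop}\label{prop:vel}
There is $\ep_1>0$ such that the following holds for $g\in Y$ with $\|\nabla g\|<\ep_1$. The map $g\mapsto U[g]$ takes values in $Y$, is Lipschitz on bounded sets, and satisfies $\|U\|_Y\lesssim\|g\|_Y$. Moreover $W=-w+N$, and
\begin{align}
\|\nabla U\|&\lesssim\|\nabla_xg\|,\label{v1}\\
\|\nabla_xV\|+\|\nabla W\|&\lesssim\|\nabla w\|+\|\nabla_xg\|^2,\label{v2}\\
\|\nabla N\|&\lesssim\|\nabla g\|\|\nabla w\|+\|\nabla_xg\|^2.\label{v3}
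\end{align}
In (R), $\|U\|_p\lesssim\|g\|_p$. In (C), $\|U\|\lesssim\|\nabla_xg\|$ and $\av{W-V\cdot\nabla_xg}=0$. Finally, let $g_\ell$ be bounded in $Y$ with $\|\nabla g_\ell\|\le\ep_1/2$. If $g_\ell\to g$ locally uniformly, then $U[g_\ell]\to U[g]$ locally uniformly.
\end{prop}

\begin{proof}
We work in the variables $(x,r)$, in which $\Phi=(x,r+g)$. Let $\PP^\perp=I-\PP=\nabla\Delta^{-1}\operatorname{div}$. For $U=(V,W)\in Y$ consider the vector fields
$$
A=U+W\nabla g+ag\,e_d,\qquad B=U+(g_rV,\,-V\cdot\nabla_xg).
$$
We first solve the system $\PP A=0$, $\PP^\perp B=0$. Looking at each block, we see that it is equivalent to
\begin{equation}\label{local}
\operatorname{curl}A=0,\qquad\operatorname{div}B=0,\qquad\text{and in (C): }\av{A_i}=0\ (i\le n),\ \ \av{B_d}=0 .
\end{equation}
It is also equivalent to $U=U^0+\cB(g,U)$, where
$$
U^0=-\PP(ag\,e_d),\qquad\cB(g,U)=-\PP(W\nabla g)-\PP^\perp(g_rV,\,-V\cdot\nabla_xg).
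$$

The linear term is $U^0=(V^0,-w)$ with $V^0=\nabla_x\partial_r\Delta^{-1}(ag)$. Every entry of $\nabla U^0$ is a combination of the operators in Lemma \ref{lem:X}(ii) applied to $a\nabla_xg$. In addition, $\partial_lV_i^0=\partial_l\partial_i\Delta_x^{-1}\partial_rw$ for $i,l\le n$. Hence
\begin{equation}\label{U0}
\|\nabla U^0\|\lesssim\|\nabla_xg\|,\qquad\|\nabla_xV^0\|\lesssim\|\nabla w\| .
\end{equation}
In (R), $\|U^0\|_p\lesssim\|g\|_p$. In (C), $\av{U^0}=0$, so $\|U^0\|\lesssim\|\nabla_xg\|$.

The bilinear term satisfies $\|\cB(g,U)\|\lesssim\|\nabla g\|\|U\|$, and in (R) also $\|\cB(g,U)\|_p\lesssim\|\nabla g\|\|U\|_p$. When we differentiate it, the second derivatives of $g$ cancel. Indeed $\PP\nabla(W\partial_lg)=0$, and so for $l\le d$
$$
\partial_l\cB=-\PP(\partial_lW\,\nabla g-\partial_lg\,\nabla W)-\partial_l\nabla\Delta^{-1}(g_r\divx V-V_r\cdot\nabla_xg).
$$
This identity holds for finite sums of blocks and extends to $Y$ by density. With $\Gamma=\|\nabla_xV\|+\|\nabla W\|$ it gives
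\begin{equation}\label{null}
\|\nabla\cB(g,U)\|\lesssim\|\nabla g\|\,\Gamma+\|\nabla_xg\|\|V_r\| .
\end{equation}
The point is that the shear $V_r$ is multiplied only by the slope $\nabla_xg$.

For small $\ep_1$, the operator $\cB(g,\cdot)$ therefore has norm at most $1/2$ on $Y$, on $X$, for the seminorm $\|\nabla\cdot\|$, and in (R) on $L^p$. The unique solution in $Y$ is the series
$$
U=\sum_{m\ge0}\cB(g,\cdot)^mU^0 .
$$
This gives the Lipschitz dependence, \eqref{v1}, and the bounds for $\|U\|_Y$, $\|U\|_p$ and $\|U\|$. By \eqref{U0}, \eqref{null} and \eqref{v1},
$$
\Gamma\lesssim\|\nabla w\|+\|\nabla g\|\,\Gamma+\|\nabla_xg\|^2 ,
$$
which proves \eqref{v2} after decreasing $\ep_1$. Then \eqref{v3} follows from \eqref{null}, with $N=\cB_d(g,U)$. The condition $\av{B_d}=0$ says that $\av{W-V\cdot\nabla_xg}=0$.

Next we check that $u=U\circ\Phi^{-1}$ is the velocity \eqref{darcy}. The pull-back under $\Phi$ of the one-form $u\cdot(dx,dy)+\rho\,dy$ is
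$$
A\cdot(dx,dr)+d\Big(g\rho_*(r)+\int_0^r\rho_*\Big),
$$
which is exact by \eqref{local}. So $u+\rho e_d$ is a gradient, with a periodic potential in (C). The field $B$ equals $\det(D\Phi)\,(D\Phi)^{-1}U$. So $\nabla\cdot u=0$, and in (C) the flux of $u$ through the level sets, hence through horizontal planes, is zero. Thus $u+\PP(\theta e_d)$ is curl free, divergence free and in $L^p$, and in (C) it has zero mean. By Liouville's theorem it vanishes.

For the last statement, note that the fields $U[g_\ell]$ are bounded in $Y$, hence uniformly Lipschitz. Any locally uniform limit point belongs to $Y$. Since $\nabla g_\ell\to\nabla g$ weak* in $L^\infty$, the conditions \eqref{local} pass to the limit. By uniqueness the limit point is $U[g]$.
\end{proof}

\section{A global existence result for the level sets}\label{sec:global}

The dissipation associated with the norm $\|\nabla g\|$ is
$$
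\cD=\sum_{(k,j)\in\cI}4^{k-j}m_{k,j}\|P_{k,j}\nabla g\|_p .
$$
By the Bernstein and Cauchy--Schwarz inequalities we have the analogue of \eqref{CS},
\begin{equation}\label{interp}
\|\nabla_xg\|\approx\sum_{(k,j)\in\cI}2^{k-j}m_{k,j}\|P_{k,j}\nabla g\|_p\le\|\nabla g\|^{1/2}\cD^{1/2}.
\end{equation}
For a time interval $I$ we put
$$
\cE(I)=\sum_{k,j}m_{k,j}\sup_{t\in I}\|P_{k,j}\nabla g\|_p+\int_I(\cD+\|\nabla w\|)\,dt+\Big(\int_I\|\nabla_xg\|^2dt\Big)^{1/2}.
$$

\begin{thm}\label{thm:g}
Let $g_0\in Y$, with $\av{g_0}=0$ in (C). If $\|\nabla g_0\|$ is small enough, then \eqref{eq:g} has a solution $g\in C([0,\infty);Y)$ with $g(0)=g_0$, and
\begin{equation}\label{main}
\cE([t_0,\infty))\le C\|\nabla g(t_0)\|\qquad\text{for every }t_0\ge0 .
\end{equation}
Moreover $\|\nabla g(t)\|\to0$ as $t\to\infty$. The density \eqref{rho} is the only Lipschitz solution of \eqref{IPM} with its initial data, and
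\begin{equation}\label{uint}
\int_0^\infty\big(\|\nabla u_d\|_\infty+\|\nabla_xu\|_\infty+\|\partial_yu\|_\infty^2\big)\,dt\le C\|\nabla g_0\| .
\end{equation}
\end{thm}

The proof occupies the rest of this section. We add a horizontal viscosity $\nu\ge0$ and consider
\begin{equation}\label{eq:reg}
g_t+V\cdot\nabla_xg+w=N+\nu\Delta_xg .
\end{equation}
Section \ref{ss:lin} treats \eqref{eq:reg} as a linear equation for $g$, with $V$ and $N$ given. In Section \ref{ss:reg} we obtain global solutions of the nonlinear problem for $\nu>0$, with bounds independent of $\nu$. We remove the viscosity in Section \ref{ss:limit} and return to the density in Section \ref{ss:density}.

\subsection{A linear estimate}\label{ss:lin}

We begin by showing that on each small rectangle the operator $g\mapsto w$ is close to multiplication by a positive function. Put
$$
\cC_Q=\|[P_Q,b]q\|_p+\|[P_Q,b]\nabla_xw\|_p,\qquad\lambda_Q(s)=\frac{b(s)|\zeta|^2}{\eta^2+b(s)^2|\zeta|^2}.
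$$
In (R) we have $\cC_Q=0$. There is $c_0>0$, independent of $K$, with $c_04^{k-j}\le\lambda_Q\le c_0^{-1}4^{k-j}$.

\begin{lemma}\label{lem:freeze}
If $K$ is large enough, then for all $g\in Y$ and all $Q$
$$
\|\nabla w_Q-\lambda_Q\nabla g_Q\|_p\le\tfrac12c_04^{k-j}\|\nabla g_Q\|_p+C\,\cC_Q .
$$
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $K$. Applying $P_Q$ to \eqref{wsys}, we find
\begin{align*}
e_1&:=i\eta w_Q-bq_Q=(i\eta-\partial_s)w_Q+[P_Q,b]q,\\
e_2&:=i\eta q_Q-b|\zeta|^2w_Q+|\zeta|^2g_Q\\
&\phantom{:}=(i\eta-\partial_s)q_Q-b(\Delta_x+|\zeta|^2)w_Q+(\Delta_x+|\zeta|^2)g_Q-\divx[P_Q,b]\nabla_xw .
\end{align*}
Since $b$ does not depend on $x$, the commutator $[P_Q,b]\nabla_xw$ has horizontal spectrum in $|\xi'|\le2^{k+1}$. The first line gives $\|q_Q\|_p\le C(2^j\|w_Q\|_p+\cC_Q)$. Using \eqref{freeze} and $k\le j+1$, we obtain
$$
2^j\|e_1\|_p+\|e_2\|_p\le CK^{-1}\big(4^j\|w_Q\|_p+4^k\|g_Q\|_p\big)+C2^j\cC_Q .
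$$
Now $be_2+i\eta e_1=-(\eta^2+b^2|\zeta|^2)(w_Q-\lambda_Qg_Q)$, and so
$$
\|w_Q-\lambda_Qg_Q\|_p\le CK^{-1}\big(\|w_Q\|_p+4^{k-j}\|g_Q\|_p\big)+C2^{-j}\cC_Q .
$$
For large $K$ this implies $\|w_Q\|_p\le C4^{k-j}\|g_Q\|_p+C2^{-j}\cC_Q$. We insert both bounds into
$$
\nabla w_Q-\lambda_Q\nabla g_Q=(\nabla-i\xi_Q)w_Q-\lambda_Q(\nabla-i\xi_Q)g_Q+i\xi_Q(w_Q-\lambda_Qg_Q).
$$
By \eqref{freeze} and $2^j\|g_Q\|_p\le C\|\nabla g_Q\|_p$, the norm of the left side is at most $CK^{-1}4^{k-j}\|\nabla g_Q\|_p+C\cC_Q$.
\end{proof}

From now on $K$ is fixed. The commutators $\cC_Q$ are not small, since $b$ is not close to a constant. They are of lower order, however, and will be controlled by finitely many horizontal Fourier modes. In (C), write $F_\kappa$ for the Fourier coefficient in $x$ with index $\kappa\in\Z^n$. For $\kappa\neq0$, \eqref{wdef} says that $w_\kappa=T_\kappa g_\kappa$, where
$$
T_\kappa\phi=(1-|\kappa|^{-2}\partial_r^2)^{-1}(a\phi).
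$$
This is a bounded operator on the space $C_b(\R)$ of bounded continuous functions, with norm at most $M$.

\begin{lemma}\label{lem:semi}
For $\kappa\ne0$ we have $\displaystyle\int_0^\infty\|T_\kappa e^{-tT_\kappa}\phi\|_\infty\,dt\le C\|\phi\|_{C^\tau}$.
\end{lemma}

\begin{proof}
We will use only that $a$ is continuous and $M^{-1}\le a\le M$. After a dilation in $r$, which does not increase $\|\phi\|_{C^\tau}$, we may assume $|\kappa|=1$. Write $T=T_\kappa$.

We first bound the resolvent by the usual exponential weight argument. Let $\lambda\ne0$ with $|\arg\lambda|\le3\pi/4$, and suppose that $(\lambda+T)f=\phi$ with $f\in C_b(\R)$. Put $\mu=1/\lambda$ and $\psi=Tf$. Then $\psi,\psi',\psi''$ are bounded, and
$$
f=\mu(\phi-\psi),\qquad-\psi''+(1+\mu a)\psi=\mu a\phi .
$$
Let $\vartheta=\arg\mu$, $\Lambda=(1+|\mu|)^{1/2}$ and $\varpi(r)=e^{-\delta\Lambda|r-r_0|}$, with $\delta>0$ small. Multiply the equation by $e^{-i\vartheta/2}\bar\psi\varpi^2$, integrate, and take real parts. This gives
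$$
\cos\tfrac\vartheta2\int\varpi^2\big(|\psi'|^2+(1+|\mu|a)|\psi|^2\big)\le2\delta\Lambda\int\varpi^2|\psi||\psi'|+M|\mu|\int\varpi^2|\phi||\psi| .
$$
Since $\cos(\vartheta/2)\ge\cos(3\pi/8)$, a choice of $\delta$ depending only on $M$ yields
$$
S:=\int\varpi^2(|\psi'|^2+\Lambda^2|\psi|^2)\lesssim|\mu|^2\Lambda^{-2}\int\varpi^2|\phi|^2\lesssim|\mu|^2\Lambda^{-3}\|\phi\|_\infty^2 .
$$
Also $|\psi(r_0)|^2\le2\int|\varpi\psi||(\varpi\psi)'|\lesssim\Lambda^{-1}S$. As $r_0$ is arbitrary and $|\mu|\le\Lambda^2$, we get $\|\psi\|_\infty\lesssim\|\phi\|_\infty$. Hence $\|f\|_\infty\lesssim|\lambda|^{-1}\|\phi\|_\infty$.

The operator $\lambda+T$ is invertible for large $|\lambda|$. By the method of continuity it is invertible in the whole sector, and its inverse has norm at most $C/|\lambda|$. The Cauchy integral for the semigroup \cite[Chapter 2]{Lu} then shows that $T^me^{-tT}$ has norm at most $Ct^{-m}$ on $C_b(\R)$, for $m=0,1,2$.

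For $t\le1$ the integrand is at most $C\|\phi\|_\infty$. For $t\ge1$, let $\phi_2$ be a mollification of $\phi$ at scale $t^{-1/2}$, and let $\phi_1=\phi-\phi_2$. Then $\|\phi_1\|_\infty\lesssim t^{-\tau/2}\|\phi\|_{C^\tau}$. Also $\phi_2=T\phi_3$, where $\phi_3=(\phi_2-\phi_2'')/a$ satisfies $\|\phi_3\|_\infty\lesssim t^{1-\tau/2}\|\phi\|_{C^\tau}$. Therefore
$$
\|Te^{-tT}\phi\|_\infty\lesssim t^{-1}\|\phi_1\|_\infty+t^{-2}\|\phi_3\|_\infty\lesssim t^{-1-\tau/2}\|\phi\|_{C^\tau}.\qedhere
$$
\end{proof}

\begin{prop}\label{prop:lin}
Let $\nu\ge0$ and $g,V,N\in C([0,T];Y)$, with $\av g=0$ in (C). Suppose that \eqref{eq:reg} holds in the sense of distributions, with $w$ given by \eqref{wdef}. Then, with a constant independent of $\nu$ and $T$,
$$
\cE([0,T])\lesssim\|\nabla g(0)\|+\int_0^T\cR\,dt .
$$
Here $\cR=\|\nabla N\|+\|\nabla_xV\|\|\nabla g\|+\|\partial_sV\|\|\nabla_xg\|$, with the additional term $\|V\|\|\nabla_xg\|$ in (C).
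\end{prop}

\begin{proof}
Let $G=\nabla g$. By the equation, $G_Q$ and all its space derivatives are $C^1$ in time with values in $L^p$. They satisfy
$$
\partial_tG_Q+V\cdot\nabla_xG_Q+\lambda_QG_Q-\nu\Delta_xG_Q=H_Q-(\nabla w_Q-\lambda_QG_Q),
$$
where
$$
H_Q=P_Q\Big(\nabla N-\sum_{i\le n}\nabla V_i\,\partial_ig\Big)-[P_Q,V]\cdot\nabla_xG .
$$
The product $V\cdot\nabla_xG$ is understood as $\sum_i\partial_i(V_iG)-G\divx V$. In (R) we multiply by $|G_Q|^{p-2}\overline{G_Q}$ and integrate. In (C) we apply the maximum principle for bounded solutions to $\operatorname{Re}(e\cdot G_Q)$, for unit vectors $e\in\mathbb C^d$. In both cases the viscous term has a favorable sign. With Lemma \ref{lem:freeze} we obtain, for almost every $t$,
\begin{equation}\label{cell}
\frac d{dt}\|G_Q\|_p+\frac{c_0}24^{k-j}\|G_Q\|_p\le\|H_Q\|_p+\|\divx V\|_\infty\|G_Q\|_p+C\cC_Q .
\end{equation}

To estimate the commutator in $H_Q$ we expand $G$ into blocks. This is allowed because $G\mapsto[P_Q,V]\cdot\nabla_xG$ is continuous from $X$ to $L^p$. By Lemma \ref{lem:comm} and \eqref{interp},
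\begin{align*}
\sum_Qm_Q\|[P_Q,V]\cdot\nabla_xG\|_p&\lesssim\sum_{(k,j)\in\cI}\big(2^{-k}\|\nabla_xV\|+2^{-j}\|\partial_sV\|\big)2^km_{k,j}\|P_{k,j}G\|_p\\
&\lesssim\|\nabla_xV\|\|\nabla g\|+\|\partial_sV\|\|\nabla_xg\| .
\end{align*}
Hence $\sum m_Q\|H_Q\|_p\lesssim\cR$. Put $\cC=\sum m_Q\cC_Q$. Lemma \ref{lem:freeze} also gives $\|\nabla w\|\lesssim\cD+\cC$. We integrate \eqref{cell} in time, take the supremum in time for each $Q$, and sum with the weights $m_Q$. Using \eqref{fine} and \eqref{interp}, we arrive at
\begin{equation}\label{almost}
\cE([0,T])\lesssim\|\nabla g(0)\|+\int_0^T(\cR+\cC)\,dt .
\end{equation}
In (R) we are done, since $\cC=0$.

In (C), both $q=\partial_sw/b$ and $\nabla_xw$ have zero mean. By Lemma \ref{lem:comm}, for every $J\geq0$,
$$
\cC\lesssim\sum_{(k,j)\in\cI}2^{-\sigma j}m_{k,j}\big(\|P_{k,j}q\|_\infty+\|P_{k,j}\nabla_xw\|_\infty\big)\le C2^{-\sigma J}\|\nabla w\|+C_J\|\nabla w\|_\infty .
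$$
Blocks with $j\le J'$ contain only modes with $|\kappa|\le2^{J'+1}$, so
$$
\|\nabla w\|_\infty\le C2^{-\tau J'}\|\nabla w\|+C_{J'}\sum_{0<|\kappa|\le2^{J'+1}}\|w_\kappa\|_\infty .
$$
Given $\delta>0$, we choose first $J$ and then $J'$, and obtain
\begin{equation}\label{low}
\cC\le\delta\|\nabla w\|+C_\delta\sum_{0<|\kappa|\le C_\delta}\|w_\kappa\|_\infty .
\end{equation}
For these modes we treat the transport term as a source. With $S=N-V\cdot\nabla_xg$,
$$
\partial_tg_\kappa+(T_\kappa+\nu|\kappa|^2)g_\kappa=S_\kappa .
$$
By Lemma \ref{lem:X}, $\|S_\kappa\|_{C^\tau}\lesssim\|S-\av S\|\lesssim\cR$ and $\|g_\kappa(0)\|_{C^\tau}\lesssim\|\nabla g(0)\|$. Duhamel's formula and Lemma \ref{lem:semi} give
$$
\int_0^T\|w_\kappa\|_\infty\,dt\lesssim\|\nabla g(0)\|+\int_0^T\cR\,dt .
$$
We insert this and \eqref{low} into \eqref{almost}. The integral $\int_0^T\|\nabla w\|\,dt$ is finite, so for small $\delta$ it can be absorbed by the left side.
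\end{proof}

\subsection{A priori bounds and the regularized model}\label{ss:reg}

From now on $V$ and $N$ in \eqref{eq:reg} are the functions of $g$ given by Proposition \ref{prop:vel}. For $\nu=0$, \eqref{eq:reg} is then the same as \eqref{eq:g}. In (C) the mean $\av g$ is conserved, since $\av{W-V\cdot\nabla_xg}=0$, and we always take it to be zero.

\begin{lemma}\label{lem:apriori}
There are $\ep_2>0$ and $C_1\ge1$ with the following property. Let $\nu\ge0$, and let $g\in C([0,T];Y)$ solve \eqref{eq:reg}, with $\|\nabla g\|<\ep_1$ on $[0,T]$ and $\|\nabla g(0)\|\le\ep_2$. Then
$$
\cE([0,T])\le2C_1\|\nabla g(0)\|\le\ep_1/2 .
$$
\end{lemma}

\begin{proof}
Proposition \ref{prop:vel} gives
$$
\cR\lesssim\|\nabla g\|\|\nabla w\|+\|\nabla_xg\|^2 .
$$
Let $E(t)$ be the quantity $\cE([0,t])$ with its first term replaced by $\sup_{[0,t]}\|\nabla g\|$. It is continuous, and $E(0)=\|\nabla g(0)\|$. By Proposition \ref{prop:lin}, for some $C_1\geq1$,
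$$
E(t)\le\cE([0,t])\le C_1\|\nabla g(0)\|+C_1E(t)^2 .
$$
Take $\ep_2=\min\{1/(8C_1^2),\ \ep_1/(4C_1)\}$. By continuity $E(t)\le2C_1\|\nabla g(0)\|$ on $[0,T]$, and the same bound for $\cE$ follows.
\end{proof}

Now let $\nu>0$ and $\|\nabla g_0\|\le\ep_2/(2C_1)$. We solve
\begin{equation}\label{duh}
g(t)=e^{\nu t\Delta_x}g_0+\int_0^te^{\nu(t-t')\Delta_x}(W-V\cdot\nabla_xg)(t')\,dt' .
\end{equation}
The operators $e^{t\Delta_x}$ are averages of translations. They form a strongly continuous contraction semigroup on $X$ and on $Y$, and $\|\nabla_xe^{t\Delta_x}F\|\lesssim t^{-1/2}\|F\|$. From
$$
\nabla(V\cdot\nabla_xg)=\sum_{i\le n}\big(\nabla V_i\,\partial_ig-\partial_iV_i\,\nabla g+\partial_i(V_i\nabla g)\big)
$$
we get $\|e^{t\Delta_x}(V\cdot\nabla_xg)\|_Y\lesssim(1+t^{-1/2})\|V\|_Y\|g\|_Y$. Since $g\mapsto U[g]$ is Lipschitz on bounded sets, the contraction principle gives a local solution $g^\nu\in C([0,T];Y)$ of \eqref{duh}. Its lifespan is bounded below in terms of $\nu$, $\|g_0\|_Y$ and $\ep_1-\|\nabla g_0\|$.

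By Lemma \ref{lem:apriori}, $\|\nabla g^\nu\|\le\ep_1/2$ as long as the solution exists. In (C) this also bounds $\|g^\nu\|_\infty$. In (R) we have $\|W-V\cdot\nabla_xg\|_p\lesssim\|g\|_p$, so that $\|g^\nu(t)\|_p\le e^{Ct}\|g_0\|_p$. Thus $g^\nu$ is global. It is bounded in $C([0,T];Y)$ for each $T$, uniformly in $\nu$.

\subsection{The limit $\nu\to0^+$}\label{ss:limit}

The functions $g^\nu$ are uniformly Lipschitz in space. By \eqref{duh}, for $t,t'\in[0,T]$,
$$
\|g^\nu(t)-g^\nu(t')\|_\infty\le C_T\big(\sqrt{\nu|t-t'|}+|t-t'|\big).
$$
So along a sequence $\nu\to0^+$ they converge locally uniformly to a function $g$. The blocks of $\nabla g^\nu$ converge pointwise. By Fatou's lemma, $g\in L^\infty_{loc}([0,\infty);L^p)$ and
\begin{equation}\label{CLbound}
\sum_{k,j}m_{k,j}\sup_{t\ge0}\|P_{k,j}\nabla g(t)\|_p\le2C_1\|\nabla g_0\|\le\ep_2 .
\end{equation}
By the last part of Proposition \ref{prop:vel}, $U[g^\nu(t)]\to U[g(t)]$ locally uniformly for every $t$, with bounds that are locally uniform in time. Also $\nabla g^\nu\to\nabla g$ weak* in $L^\infty$. Hence $g$ solves \eqref{eq:g} in the sense of distributions.

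The equation gives $g_t\in L^\infty_{loc}([0,\infty);L^p)$, so $g$ and its blocks are continuous in time with values in $L^p$. With \eqref{CLbound} and dominated convergence we conclude that $g\in C([0,\infty);Y)$. Since $\|\nabla g(t_0)\|\le\ep_2$ for every $t_0$, Lemma \ref{lem:apriori} with $\nu=0$ proves \eqref{main}.

Let $\delta>0$. By \eqref{CLbound}, all but finitely many blocks contribute less than $\delta$ to $\|\nabla g(t)\|$, uniformly in $t$. Thus $\|\nabla g(t)\|\le\delta+C_\delta\cD(t)$. Since $\cD$ is integrable, $\liminf_{t\to\infty}\|\nabla g(t)\|=0$. By \eqref{main} the limit is zero.

\subsection{The density and uniqueness}\label{ss:density}

By \eqref{eq:g}, $g$ is $C^1$ in all variables, and so is $\rho$. Differentiating \eqref{rho}, we get
\begin{equation}\label{chain}
\begin{gathered}
(\rho_t,\nabla_x\rho,\partial_y\rho)\circ\Phi=\frac{(g_t,\nabla_xg,-1)}{b+g_s},\\
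\partial_yu\circ\Phi=\frac{U_s}{b+g_s},\qquad\nabla_xu\circ\Phi=\nabla_xU-\frac{U_s\otimes\nabla_xg}{b+g_s}.
\end{gathered}
\end{equation}
The first identity turns \eqref{eq:g} into $\rho_t+u\cdot\nabla\rho=0$, so $\rho$ is a Lipschitz solution. The other two, together with \eqref{v1}, \eqref{v2} and \eqref{main}, give \eqref{uint}.

Let $(\rho^1,u^1)$ and $(\rho^2,u^2)$ be Lipschitz solutions with the same data. Their velocities are bounded on bounded time intervals, because $\PP$ maps $\theta e_d$ into $L^\infty$ when $\theta\in L^p\cap W^{1,\infty}$. The difference $\Theta=\rho^1-\rho^2$ solves
$$
\Theta_t+u^1\cdot\nabla\Theta=\PP(\Theta e_d)\cdot\nabla\rho^2 .
$$
In (R) we multiply by $|\Theta|^{p-2}\Theta$ and a cutoff function, integrate, and remove the cutoff. This gives $\|\Theta(t)\|_p^p\le C_T\int_0^t\|\Theta\|_p^p\,dt'$ for $t\le T$, so $\Theta=0$.

In (C), the mean of $\PP(\Theta e_d)$ is zero. Its Fourier coefficient with index $\kappa\ne0$ is the convolution in $y$ of $\Theta_\kappa$ with a kernel bounded by $|\kappa|e^{-|\kappa||y|}$. By the Young and Parseval inequalities,
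$$
\int e^{-|y|}|\PP(\Theta e_d)|^2\,dxdy\lesssim\int e^{-|y|}\Theta^2\,dxdy .
$$
We multiply the equation by $e^{-|y|}\Theta$ and integrate, and Gronwall's inequality gives $\Theta=0$. This completes the proof of Theorem \ref{thm:g}.\qed

\section{Global existence for H\"older data with small slope}\label{sec:holder}

Let $\rho_0$ be a $C^1$ density on $\T^n\times\R$ with $\partial_y\rho_0\le-1/M$. Define its level sets by $\rho_0(x,f_0(x,s))=-s$, and let $f_*=\av{f_0}$ be their mean height. The \emph{stratified rearrangement} of $\rho_0$ is the function $\rho_*$ with $\rho_*(f_*(s))=-s$.

\begin{thm}\label{thm:holder}
Let $d=n+1\ge2$, $0<\gamma<\alpha<1$ and $M\ge1$. There are positive constants $\ep_0,c,C$, depending only on $d,\alpha,\gamma,M$, with the following property. Suppose that $\rho_0\in C^1(\T^n\times\R)$ satisfies
$$
\partial_y\rho_0\le-\frac1M,\qquad\|\nabla\rho_0\|_{C^\alpha}\le M,\qquad\ep:=\|\nabla_x\rho_0\|_\infty\le\ep_0 .
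$$
Then \eqref{IPM} has a unique global Lipschitz solution with initial data $\rho_0$. The density is $C^1$ in space and time. For all $t\ge0$,
\begin{equation}\label{decay}
\|\rho(t)-\rho_*\|_{C^{1,\gamma}}+\|u(t)\|_{C^{1,\gamma}}\le C\ep^c(1+t)^{-c},
\end{equation}
where $\rho_*$ is the stratified rearrangement of $\rho_0$. Moreover
\begin{equation}\label{uint2}
\int_0^\infty\big(\|\nabla u_d\|_\infty+\|\nabla_xu\|_\infty+\|\partial_yu\|_\infty^2\big)\,dt\le C\ep^c .
\end{equation}
\end{thm}

\begin{rem}
Let $\rho_{\rm eq}(y)$ be any steady state with $\rho_{\rm eq}'\in C^\alpha$ and $\sup\rho_{\rm eq}'<0$. The theorem applies whenever $\delta=\|\rho_0-\rho_{\rm eq}\|_{C^{1,\alpha}}$ is small. Using \eqref{decay} at time $0$ and at time $t$, we find $\sup_t\|\rho(t)-\rho_{\rm eq}\|_{C^{1,\gamma}}\le\delta+2C\delta^c$. So $\rho_{\rm eq}$ is stable, and the perturbed solution converges to a nearby steady state.
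\end{rem}

\begin{rem}
The theorem also applies in the channel $\T^n\times[0,1]$ with impermeable walls, provided that $\rho_0$ is constant on each wall. Subtracting the wall value and reflecting oddly, repeatedly across the walls, we obtain data on the cylinder that satisfy the hypotheses with a larger $M$. These reflections are symmetries of \eqref{IPM}. By uniqueness they are preserved, so $u_d=0$ on the walls.
\end{rem}

\begin{rem}
The restriction $\gamma<\alpha$ in \eqref{decay} is already needed for the linear flow \eqref{lin}. The solution with data $\cos x_1\sum_{j\ge0}2^{-(1+\alpha)j}\cos(2^jy)$ does not tend to zero in $C^{1,\alpha}$. In the norm \eqref{norm} there is no such loss, by \eqref{main}. We do not claim a uniform bound in $C^{1,\alpha}$ itself, and the exponent $c$ given by the proof is not optimal.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
We have $\nabla f_0=-(\nabla_x\rho_0,1)/\partial_y\rho_0$, with the right side evaluated at $(x,f_0)$. Therefore
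$$
M^{-1}\le\partial_sf_0\le M,\qquad\|\nabla f_0\|_{C^\alpha}\le C,\qquad\|\nabla_xf_0\|_\infty\le M\ep .
$$
So $b=f_*'$ satisfies \eqref{profile} with a larger $M$. The function $g_0=f_0-f_*$ has zero mean. By the periodicity in $x$, $\|g_0\|_\infty\le C\ep$, and we also have $\|g_0\|_{C^{1,\alpha}}\le C$.

Let $\sigma=(\alpha-\gamma)/3$. We use the norm \eqref{norm} with $\tau=\gamma$, denoted by $\|\cdot\|$, and with $\tau=\gamma+\sigma$, denoted by $\|\cdot\|_+$. Both choices satisfy $\sigma+\tau<\alpha$. Fix $\alpha'\in(\gamma+2\sigma,\alpha)$. By Lemma \ref{lem:X}(iv) and interpolation of H\"older norms,
\begin{equation}\label{small}
\|\nabla g_0\|\lesssim\|\nabla g_0\|_+\lesssim\|g_0\|_{C^{1,\alpha'}}\lesssim\ep^{(\alpha-\alpha')/(1+\alpha)} .
\end{equation}
For small $\ep_0$, Theorem \ref{thm:g} applies with both norms. By uniqueness it produces the same solution in both cases. This proves existence, uniqueness and \eqref{uint2}.

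Since $\av g=0$, only blocks with $k\ge0$ occur. Splitting at $j=J$, we get for every $J\ge0$
$$
\|\nabla g\|\le4^J\cD+2^{-\sigma J}\|\nabla g\|_+ .
$$
By \eqref{main}, $\|\nabla g(t)\|\lesssim\|\nabla g(t')\|$ for $t'\le t$. We average over $t'\in[0,t]$ and use \eqref{main} in both norms:
$$
\|\nabla g(t)\|\lesssim\big(4^Jt^{-1}+2^{-\sigma J}\big)\|\nabla g_0\|_+ .
$$
For $t\ge1$ we take $2^J=t^{1/(2+\sigma)}$. It follows that for all $t\geq0$
\begin{equation}\label{gdecay}
\|g(t)\|_{C^{1,\gamma}}+\|U(t)\|_{C^{1,\gamma}}\lesssim\|\nabla g(t)\|\lesssim(1+t)^{-\sigma/(2+\sigma)}\|\nabla g_0\|_+ .
\end{equation}

It remains to return to the variables $(x,y)$. The maps $\Phi$ and $\Phi^{-1}$ have gradients that are uniformly bounded in $C^\gamma$, so \eqref{gdecay} controls $u$. For $\theta=\rho-\rho_*$ we have $\|\theta\|_\infty\lesssim\|g\|_\infty$, and by \eqref{chain}
$$
\nabla\theta\circ\Phi=\frac{(\nabla_xg,\ g_s/b)}{b+g_s}+\big(a(f_*+g)-a(f_*)\big)e_d .
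$$
The first term is bounded in $C^\gamma$ by $C\|\nabla g\|$. The second is bounded by $C$ in $C^\alpha$ and by $C\|g\|_\infty^\alpha$ in $L^\infty$, hence by $C\|g\|_\infty^{\alpha-\gamma}$ in $C^\gamma$. Thus $\|\theta\|_{C^{1,\gamma}}\lesssim\|\nabla g\|^{\alpha-\gamma}$, and \eqref{decay} follows from \eqref{small} and \eqref{gdecay}.
\end{proof}

\section{Global existence for initial data in critical spaces}\label{sec:critical}

On $\R^d$, the equation for $\theta=\rho+y$ is invariant under $\theta(z,t)\mapsto\lambda^{-1}\theta(\lambda z,t)$. The norm $\|\nabla\theta\|_{\dot B^{d/p}_{p,1}}$ is unchanged by this scaling.

\begin{thm}\label{thm:critical}
Let $d\ge2$ and $d<p<\infty$. There are $\ep_0,C>0$, depending only on $d$ and $p$, with the following property. If $\theta_0\in B^{1+d/p}_{p,1}(\R^d)$ and $\ep:=\|\nabla\theta_0\|_{\dot B^{d/p}_{p,1}}\le\ep_0$, then \eqref{IPM} has a unique global Lipschitz solution $\rho=-y+\theta$ with $\theta(0)=\theta_0$. It satisfies
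$$
\sup_{t\ge0}\|\nabla\theta(t)\|_\infty+\int_0^\infty\big(\|\nabla u_d\|_\infty+\|\nabla_xu\|_\infty+\|\partial_yu\|_\infty^2\big)\,dt\le C\ep,
$$
and $\|\nabla\theta(t)\|_\infty+\|\nabla u(t)\|_\infty\to0$ as $t\to\infty$.
\end{thm}

\begin{rem}
By the Besov embeddings, this includes small data in $B^{1+d/2}_{2,1}(\R^d)$, and in $H^k(\R^d)$ for every $k>1+d/2$. For $d=2$ the theorem should be regarded as a variant of the critical result of \cite{BCSW}. The case that we believe to be new is $d\ge3$.
\end{rem}

\begin{proof}
We have $\|\nabla\theta_0\|_\infty\lesssim\ep$. So $(x,y)\mapsto(x,y-\theta_0(x,y))$ is a bi-Lipschitz diffeomorphism, with constants close to one. Its inverse is $\Phi_0=(x,s+g_0)$, where $g_0=\theta_0\circ\Phi_0\in L^p$ and
$$
\nabla g_0=H\circ\Phi_0,\qquad H=\frac{\nabla\theta_0}{1-\partial_y\theta_0}\in L^p .
$$
Since $0<d/p<1$, the $\dot B^{d/p}_{p,1}$ norm of $F\in L^p$ is equivalent to $\int\|F(\cdot+z)-F\|_p|z|^{-d-d/p}\,dz$. This shows that $\|H\|_{\dot B^{d/p}_{p,1}}\lesssim\ep$. The same norm is obtained by real interpolation between $L^p$ and $\dot W^{1,p}$, so composition with $\Phi_0$ changes it by a bounded factor. By Lemma \ref{lem:X}(iv), $g_0\in Y$ and $\|\nabla g_0\|\lesssim\ep$.

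We now apply Theorem \ref{thm:g} in the setting (R). By \eqref{chain}, $\nabla\theta\circ\Phi=\nabla g/(1+g_s)$. Together with \eqref{v1} this gives $\|\nabla\theta\|_\infty+\|\nabla u\|_\infty\lesssim\|\nabla g\|$, and all the statements follow.
\end{proof}

\end{document}
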